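\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\GA}{\mathbf{\Gamma}}

\begin{document}
\title{On Order Patterns of Multiplicative Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:\mb N\to(0,\infty)$ be multiplicative. We study the orderings of $f(n+1),\ldots,f(n+k)$ for arbitrary $k$. Unless $\log f$ has finite concentration, we show that each ordering has logarithmic density exactly $1/k!$, even if successive values must differ by a large factor. We deduce that $f$ exhibits every ordering of every length infinitely often if and only if there are no $\lambda$ and $Q$ such that $f(n)\asymp n^{\lambda}$ for $(n,Q)=1$. This extends Mangerel's solution of S\'ark\"ozy's local extrema conjectures to all patterns.

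The main step is to show that arbitrary bounded functions of the $y$-rough parts of $k$ consecutive integers up to $x$ are asymptotically independent when $\log y/\log\log x\to\infty$. This range is sharp. The proof uses the recently established zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}
\maketitle

\section{Introduction}
Let $k\ge2$, let $\pi$ be a permutation of $\{1,\ldots,k\}$ and let $\omega\ge1$. To a function $f:\mb N\to(0,\infty)$ we attach the set
$$
\mc O_f(\pi,\omega):=\{n\in\mb N:\ f(n+\pi(j+1))>\omega f(n+\pi(j))\text{ for all }1\le j<k\}.
$$
When $k=3$, two of the six permutations give local maxima of $f$ and two give local minima. S\'ark\"ozy \cite[Conj.~53, 54]{Sar} asked which multiplicative functions have infinitely many local extrema, and which have extrema that are arbitrarily pronounced. Mangerel \cite{Man} recently settled both questions, obtaining sets of positive upper logarithmic density. Here we treat every pattern of every length, and in the generic case we compute its density.

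We write $\delta(\mc A)$ for the limit of $(\log x)^{-1}\sum_{n\le x,\,n\in\mc A}1/n$ when it exists, and $\underline\delta(\mc A)$ for the lower limit. As in \cite{Man}, a real additive function $g$ has \emph{finite concentration} if, for some $\lambda\in\mb R$,
\begin{equation}\label{eq:fc}
\sum_p\frac{\min\{1,(g(p)-\lambda\log p)^2\}}{p}<\infty .
\end{equation}
Our main result needs no hypothesis on the size or regularity of $f$.

\begin{thm}[All patterns are equally likely]\label{thm:equi}
Let $f:\mb N\to(0,\infty)$ be multiplicative, and suppose that $\log f$ does not have finite concentration. Then for all $k$, $\pi$ and $\omega$,
$$
\delta(\mc O_f(\pi,\omega))=\frac1{k!}.
$$
\end{thm}

The remaining functions are governed by a single invariant.

\begin{defn}[Defect]
The \emph{defect} $b(f)$ is the least number of prime factors of a squarefree integer $Q$ such that, for some $\lambda\in\mb R$,
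$$
\sup_{(n,Q)=1}|\log(f(n)/n^{\lambda})|<\infty .
$$
If there is no such $Q$ we put $b(f)=\infty$.
\end{defn}

For completely multiplicative $f$, the defect is the minimum over $\lambda$ of the number of primes with $f(p)\ne p^\lambda$. The main theorem of \cite{Man} says that $b(f)\le1$ if the local maxima or minima of some fixed ratio $\omega$ have logarithmic density $0$.

\begin{thm}[Classification]\label{thm:class}
Let $f:\mb N\to(0,\infty)$ be multiplicative.
\begin{enumerate}[(a)]
\item If $b(f)\ge k-1$, then $\underline\delta(\mc O_f(\pi,\omega))>0$ for all $\pi$ of length $k$ and all $\omega$.
\item If $b(f)\le k-2$ and $\omega$ is large enough, then $\mc O_f(\pi,\omega)$ is empty for all $\pi$ of length $k$.
\item The sets $\mc O_f(\pi,1)$ are infinite for all $\pi$ of all lengths if and only if $b(f)=\infty$.
\end{enumerate}
\end{thm}

We record two special cases of Theorem \ref{thm:equi}. Let $P^+(n)$ be the largest prime factor of $n$.

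\begin{cor}\label{cor}
\begin{enumerate}[(a)]
\item For $f$ as in Theorem \ref{thm:equi} and any $\omega\ge1$, the set of $n$ with $f(n)>\omega\max\{f(n-1),f(n+1)\}$ has logarithmic density $1/3$. The same holds for local minima.
\item Each ordering of $P^+(n+1),\ldots,P^+(n+k)$ has logarithmic density $1/k!$.
\end{enumerate}
\end{cor}

These results come from an independence theorem, whose simplest form is the following. For a bounded function $F$ put $\tilde F(t):=t^{-1}\sum_{n\le t}F(n)$.

\begin{thm}[The threshold for independence]\label{thm:rough}
Fix $k\ge2$ and let $y=y(x)$. The estimate
$$
\frac1{\log x}\sum_{n\le x}\frac1n\Big(\prod_{j=1}^kF_j(n+j)-\prod_{j=1}^k\tilde F_j(n)\Big)=o(1)\qquad(x\to\infty)
$$
holds uniformly over all $1$-bounded $F_j$ satisfying $F_j(pn)=F_j(n)$ for $p\le y$ and $n\in\mb N$, if and only if $\log y/\log\log x\to\infty$.
\end{thm}

\begin{rem}
We use the theorem of \cite{QRH} that no Dirichlet $L$-function vanishes in $\mathrm{Re}(s)>7/8$. It enters only through Lemma \ref{lem:mix}, and any fixed zero-free half-plane would serve. Our densities are logarithmic: we do not prove Theorem \ref{thm:equi} with natural density, and we obtain no rate of convergence.
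\end{rem}

\subsection{Background and proof strategy}
\subsubsection{Historical overview}
Erd\H os \cite{Erd} proved that a monotone additive function is a multiple of the logarithm. The subsequent theory, surveyed in \cite{Man}, mostly concerns two consecutive values. Longer patterns can be counted when the large prime factors of $n$ have little influence on $f(n)$; see Klurman and Mangerel \cite{KM} for the case of cusp forms.

The opposite extreme is represented by $P^+$, whose patterns were studied by Erd\H os and Pomerance \cite{EP}. De Koninck and Doyon \cite{DKD} conjectured that each has natural density $1/k!$. For $k=2$ this was proved in logarithmic density by Ter\"av\"ainen \cite{Ter}, and in natural density in \cite{Dick}. Positive density is known for certain longer patterns \cite{TTval,Yang}. Hildebrand conjectured that a set of positive density which is almost invariant under each fixed dilation contains long strings of consecutive integers with positive density. McNamara \cite{McN} disproved this. Theorem \ref{thm:rough} shows how much invariance is needed for full independence.

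Tao's entropy decrement argument \cite{Tao1,Tao2} reduces such questions to correlations with nilsequences on intervals of length $(\log x)^{\eta}$; see \cite[Prop.~1.7]{MRTTZ}. For non-pretentious multiplicative functions, these correlations were bounded on intervals of length $x^\eta$ in \cite{MRT,MRTTZ}. For linear phases, Pilatte \cite{Pil} reached length $\exp((\log x)^{2/5+\eta})$, and Walsh \cite{Wal} reached $(\log x)^{\psi(x)}$, with $\psi\to\infty$, under GRH.

\subsubsection{Proving Theorem \ref{thm:equi}}
An arbitrary additive function has no invariance at all. We create some by deleting primes. We first normalise $g=\log f$ as in \cite[Lem.~A.1]{Man}, where the device is credited to an AI-assisted solution of a problem of Erd\H os. We then split the primes of size $(\log x)^{O(1)}$ into many interlaced classes. One class contributes little to the fluctuations of $g$, so by Ruzsa's concentration inequality it can be removed with little effect on the order patterns. What remains is exactly invariant under that class. Section \ref{sec:delete} carries this out.

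\subsubsection{Proving independence}
There is a gap between two ranges of primes. The entropy decrement argument (Section \ref{sec:setup}) needs primes below $\log x$, whereas the zero-free half-plane only controls primes above a large power of $\log x$. In Section \ref{sec:lift} we cross this gap with an inequality between the operator $\phi\mapsto\E_p\phi(p\,\cdot)$ and its adjoint.

In Section \ref{sec:rigid} we show that, for the larger primes, this operator removes all local oscillation from a nilsequence, apart from periodicity. As in \cite{MRT,MRTTZ}, a failure would give a graph of relations between nilsequences on different intervals. We extract compatible $p$-th roots of these nilsequences, in the spirit of Walsh's single-prime lifting \cite{Wal}. Instead of iterating the lifts, we use them as solutions modulo $p$ of one system of rational equations. Having solutions for many $p$ forces a rational solution.

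The negative statements are proved in Section \ref{sec:counter}, and the finite concentration case in Section \ref{sec:fin}.

\section{Obstructions to patterns and to independence}\label{sec:counter}
\begin{proof}[Proof of Theorem \ref{thm:class}(b), and of necessity in (c)]
Let $Q$ and $\lambda$ realise $b(f)<\infty$, and put $h:=\log f-\lambda\log$. For each $p\mid Q$, at most one of $n+1,\ldots,n+k$ is divisible by a power of $p$ exceeding $k$. If $b(f)\le k-2$, then $h=O(1)$ at two of these integers. The corresponding values of $f$ have bounded ratio, which proves (b).

For (c), we may assume that $h(a)\ne0$ for some $a$, since otherwise $f$ is monotone. As $h$ is additive and bounded on integers coprime to $Q$, the series $\sum_{p\nmid Q}\sup_\nu|h(p^\nu)|$ converges. Choose $y\ge aQ$ so that its tail over $p>y$ is less than $|h(a)|/4$, and set $M:=a\prod_{p\le y}p$. Then $h(n)$ is within $|h(a)|/4$ of $0$ if $n\equiv1\pmod M$, and of $h(a)$ if $n\equiv a\pmod M$. Hence $f$ is not monotone on any $2M$ large consecutive integers.
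\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{thm:rough}]
It suffices to give an example with $k=2$ and $y=(\log x)^A$, for fixed $A\ge1$. Let $z:=(\log x)^{1/2}$. By Dirichlet's approximation theorem there is $T$ with $e^z\le T\le e^{O(z)}$ and $|p^{iT}-1|\le1/\log x$ for all $p\le z$. Let $G$ be completely multiplicative, with $G(p)=p^{-iT}$ for $p\le y$ and $G(p)=1$ otherwise. Then $F(n):=n^{iT}G(n)$ has the required invariance.

Writing $G=1*\beta$, we have $\sum_d|\beta(d)|d^{-1+1/\log y}\ll_A1$. So restricting to $d\le y^K$ changes $G$ by $O_A(e^{-K})$ in mean. Fix $\e>0$ and let $x^\e\le t\le x$. Since $\sum_{m\le u}m^{iT}=o(u)$ for $u\ge T^2$, we get $\tilde F(t)=o(1)$. The same truncation and the Chinese remainder theorem give
$$
\frac1t\sum_{n\le t}F(n+1)\overline{F(n+2)}=\prod_{z<p\le y}\Big(1-\frac{2-2\cos(T\log p)}p\Big)+o(1).
$$
The product is at least $(2A)^{-4}+o(1)$, so the estimate fails for $F_1=F$, $F_2=\overline F$.
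\end{proof}

\section{Reducing to dilation-invariant functions}\label{sec:delete}
Fix $J\in\mb N$. Let $X$ be large, put $\ell:=\log X$, and let $w\le\log\log\ell$ tend to infinity with $X$. We write $p\sim P$ for $P<p\le2P$. For a residue $i\bmod J$ set
$$
\mc D_i:=\{2^m:\ m\equiv i\ (\mathrm{mod}\ J),\ \ell^{1/w}\le2^m\le\ell^w\},\qquad
\mc R_i:=\{p:\ p\sim P\text{ for some }P\in\mc D_i\}.
$$
Let $\E_n$ denote the average over the window $X<n\le X\ell^{\sqrt w}$, with weights proportional to $1/n$.

\begin{thm}[Independence in a window]\label{thm:window}
Let $F_1,\ldots,F_k$ be $1$-bounded. Suppose that, for some $i$, we have $F_j(pn)=F_j(n)$ for all $j,n$ whenever $p\le w$ or $p\in\mc R_i$. Then, uniformly in the $F_j$,
$$
\E_n\prod_{j=1}^kF_j(n+j)=\prod_{j=1}^k\tilde F_j(X)+o(1).
$$
Moreover, $\tilde F_j(n)=\tilde F_j(X)+o(1)$ throughout the window.
\end{thm}

Sufficiency in Theorem \ref{thm:rough} follows on taking $J=1$ and tiling $[x^\e,x]$ by windows with $2\ell^w\le y$. We prove Theorem \ref{thm:window} in Sections \ref{sec:setup}--\ref{sec:rigid}.

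\begin{proof}[Proof of Theorem \ref{thm:equi} assuming Theorem \ref{thm:window}]
For a real additive function $h$ put
$$
W_X(h):=\min_{\lambda\in\mb R}\Big(\lambda^2+\sum_{p\le X}\frac{\min\{1,(h(p)-\lambda\log p)^2\}}p\Big).
$$
Ruzsa \cite{Ruz} proved that, with an absolute implied constant,
\begin{equation}\label{eq:ruzsa}
\sup_a|\{n\le X:\ a\le h(n)<a+1\}|\ll X\,W_X(h)^{-1/2}.
\end{equation}
Let $g=\log f$ and fix a large $J$. For fixed $\sigma$ we have $W_X(g/\sigma)\to\infty$, since otherwise a limit point of the minimisers would yield \eqref{eq:fc}. For fixed $X$, the quantity $W_X(g/\sigma)$ decreases continuously to $0$ as $\sigma\to\infty$. So there is $\sigma=\sigma_X\to\infty$ with $W_X(g/\sigma)=\sqrt J$. The corresponding minimiser $\lambda$ is bounded. In fact $\lambda\to0$, because $g(p)/\sigma\to0$ for each $p$ and a non-zero limit point would make the sum over $p$ diverge.

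Put $g_1:=g/\sigma-\lambda\log$. Since $\lambda'^2\ge\frac12(\lambda+\lambda')^2-\lambda^2$, we have $W_X(g_1)\ge\frac12\sqrt J-o(1)$. As $g_1$ tends to $0$ at each fixed prime power, we may let $w\to\infty$ so slowly that $\sum_{p,\nu\le w}|g_1(p^\nu)|=o(1)$. By the pigeonhole principle there is $i$ with
$$
\sum_{p\in\mc R_i}\frac{\min\{1,g_1(p)^2\}}p\le J^{-1/2}.
$$
Write $g_1=g_2+g_3$, where $g_3$ is the contribution of the powers of the primes $p\le w$ and $p\in\mc R_i$. Then $W_X(g_1)\le2W_X(g_2)+2J^{-1/2}+o(1)$, so $W_X(g_2)\gg\sqrt J$. Also, $g_3(n)$ is within $1$ of a constant outside a set of $\E_n$-measure $O(J^{-1/2})+o(1)$. To see this, discard the multiples of $p^2$ for $p\in\mc R_i$, and of those $p\in\mc R_i$ with $|g_1(p)|>1$, and apply the Tur\'an--Kubilius inequality.

Let $\e:=J^{-1/4}$. By \eqref{eq:ruzsa}, we can split $\mb R$ into $O(1/\e)$ intervals of length at least $4$, each containing $g_2(n)$ for $O(\e X)$ integers $n\le X$. Theorem \ref{thm:window} applies to every bounded function of $g_2$. Hence the intervals containing $g_2(n+1),\ldots,g_2(n+k)$ are asymptotically independent and identically distributed. With probability $1-O_k(\e)$ no two of them are equal or adjacent, and each ordering of such intervals has probability $1/k!+O_k(\e)$.

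Outside the exceptional set for $g_3$, the values $g(n+j)$ then have the same ordering, with gaps at least $\sigma>\log\omega$. Thus $\mc O_f(\pi,\omega)$ has $\E_n$-measure $1/k!+O_k(\e)$ for all large $X$. Tile $\mb N$ by windows and let $J\to\infty$.
\end{proof}

\section{Reducing to correlations with nilsequences}\label{sec:setup}
\subsection{Conventions}
It is enough to prove Theorem \ref{thm:window} along an ultrafilter, so we use nonstandard analysis, as in \cite{GTZ,TZ}. From now on $X$ and $w$ are unlimited, and $k$ and $J$ are standard. Sets and functions are internal, except for general elements of $L^2$ spaces. ``Bounded'' and $O(1)$ refer to a standard bound, and $o(1)$ means infinitesimal. Internal probability measures extend to countably additive Loeb measures. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_r$ refer to the Loeb measure of $\E_n$. We write $\mc D=\mc D_i$, and call $F$ \emph{invariant} if it is bounded and has the invariance in Theorem \ref{thm:window}.

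A \emph{scale} is a number between $\ell^c$ and $\ell^{1/c}$ for some standard $c>0$. Translations by $X^{o(1)}$ have negligible effect on $\E_n$, and $n$ is equidistributed to moduli $X^{o(1)}$ up to an error $O(X^{-1/2})$. For bounded $\phi$ and $d\le\ell^{O(1)}$,
\begin{equation}\label{eq:dil}
\E_n\,d1_{d\mid n}\phi(n)=\E_n\phi(dn)+o(1).
\end{equation}
For a scale $P$ we write $S\phi(n)=S_P\phi(n):=\E_{p\sim P}\phi(pn)$, with the uniform average over primes.

Let $G/\Gamma$ be a standard nilmanifold, with $G$ connected and simply connected. Let $\mf g=\mf g_0=\mf g_1\supseteq\mf g_2\supseteq\cdots$ be the lower central series of its Lie algebra, and fix a rational basis adapted to it. For standard $s$, let $\GG$ be the group of \emph{polynomials}
$$
g(t)=\exp\Big(\sum_{j\ge0}t^jX_j\Big),\qquad X_j\in\mf g_{\lceil j/s\rceil}.
$$
Every polynomial sequence of standard degree lies in $\GG$ for large $s$. The group $\GG$ is preserved by affine changes of $t$ and by automorphisms of $G$. The subgroup $\GA:=\{g:g(\mb Z)\subseteq\Gamma\}$ is a cocompact lattice, and the coefficients $X_j$ of its elements have a standard common denominator. Until Section \ref{sec:fin}, the letter $g$ denotes a polynomial.

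An \emph{$H$-partition} is a partition of $\mb N$ into intervals of length at most $H$, such that any interval of length $H$ meets $O(1)$ of them. A \emph{local nilsequence at scale $H$} equals $\Phi(g_I(n)\Gamma)$ on each interval $I$ of an $H$-partition. Here $g_I\in\GG$ is arbitrary, while $G/\Gamma$, $s$ and the Lipschitz function $\Phi$ are standard and independent of $I$. A special case is a \emph{step function}: a bounded function that is constant on each residue class to a standard modulus within each $I$.

Let $\mc N(H)$ consist of the internal averages of local nilsequences at scale $H$ with common standard data. This is an algebra closed under conjugation, and $S_P\mc N(H)\subseteq\mc N(H/P)$ whenever $H/P$ is a scale. Its $L^2$-closure $\mc Z(H)$ is therefore the $L^2$ space of a $\sigma$-algebra. By random sampling and truncation, each $1$-bounded element of $\mc Z(H)$ is a limit of $1$-bounded local nilsequences.

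Finally, let $\mc M$ be the $L^2$-closure of the functions $\Psi(\log n,\,n\bmod Q)$, where $Q$ is standard and $\Psi$ is bounded and $O(1)$-Lipschitz in its first variable.

\subsection{Mean values}
\begin{lem}\label{lem:mean}
If $F$ is invariant, then $\tilde F(x)=\tilde F(X)+o(1)$ for $X\le x\le2X\ell^{\sqrt w}$, and $F-\tilde F(X)\perp\mc M$.
\end{lem}
\begin{proof}
For standard $Q$ and $x\ge\sqrt X$, let $m(x;a)$ be the mean of $F$ over $n\le x$ with $n\equiv a\pmod Q$. Elliott's dual form of the Tur\'an--Kubilius inequality \cite[Lem.~4.7]{Ell} gives
$$
\sum_p\frac1p|m(x;a)-m(x/p;ap^{-1})|^2\ll1,
$$
summed over the primes $p\nmid Q$ with $p\le w$ or $p\in\mc R_i$. For standard $\e>0$, call $p$ exceptional if this difference exceeds $\e$. The exceptional primes have bounded reciprocal sum.

Let $x'\asymp x$, and let $a,a'$ be units. The primes in a reduced class and in $((1+\e)^j,(1+\e)^{j+1}]$ have reciprocal sum $\gg1/j$ for large $j$. Hence there are $p,p'\le w$, non-exceptional for $(x,a)$ and $(x',a')$ respectively, with $p\equiv a$, $p'\equiv a'$ and $x/p=(1+O(\e))x'/p'$. It follows that $m(x;a)=m(x';a')+o(1)$. Invariance under the divisors of $Q$ and M\"obius inversion now give $m(x;a)=\tilde F(x)+o(1)$ for units $a$. Dividing by $(a,Q)$ extends this to every $a$.

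Now take $Q=1$. The sum of $1/\log P$ over $P\in\mc D$ with $P\ge\ell^{w^{2/3}}$ is unlimited. So for $X\le x\le2X\ell^{\sqrt w}$ we can likewise find non-exceptional $p,p'\in\mc R_i$ with $x/p\asymp X/p'$. Thus $\tilde F(x)=\tilde F(X)+o(1)$, and partial summation completes the proof.
\end{proof}

\subsection{Gowers norms and the entropy decrement}
Put $\Delta_hF(n):=F(n+h)\overline{F(n)}$, and
$$
[F]_{d,b,H}:=\E_{|h_1|,\ldots,|h_d|\le H}|\E_n\Delta_{bh_1}\cdots\Delta_{bh_d}F(n)|.
$$
For bounded $F$, up to constants and $o(1)$ errors, this dominates $\E_n\|F(n+b\,\cdot)\|_{U^d[H]}^{2^d}$. By Cauchy--Schwarz its square is dominated by the corresponding $U^{d+1}[10dH]$ average. The inverse theorem of Green, Tao and Ziegler \cite{GTZ} states that a bounded function with $U^d$ norm $\gg1$ correlates with a nilsequence of bounded complexity. Its converse is in \cite[App.~G]{GTZ4}. Applied on each interval or progression, they give the following for bounded $F$.
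\begin{enumerate}
\item[(U1)] If $F\perp\mc Z(H)$, then $[F]_{d,1,CH}=o(1)$ for all standard $d$ and $C$.
\item[(U2)] If $\Psi$ is a local nilsequence at scale $H$ along each class modulo $b$, with common standard data, then $[F]_{d,b,H}=o(1)$ implies $\langle F,\Psi\rangle=0$. Here $d$ depends only on the data.
\end{enumerate}

The next lemma is Tao's entropy decrement argument \cite{Tao1}, in the conditional form of \cite{TTodd}.

\begin{lem}\label{lem:entropy}
For bounded $F_1,\ldots,F_k$ and standard $\e>0$, there is a scale $P\in\mc D$ with
$$
\Big|\E_{p\sim P}\E_n(p1_{p\mid n}-1)\prod_jF_j(n+jp)\Big|\le\e.
$$
\end{lem}
\begin{proof}
After rounding, we may assume that the $F_j$ take values in a standard finite set. For $2^m\le\ell^{1/2}$ let $e_m$ be the average in question with $P=2^m$. Define random variables
$$
\mathbf X_m:=(F_j(n+t))_{j\le k,\ t\le3k2^m},\qquad\mathbf Y_m:=(n\bmod p)_{p\sim2^m},
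$$
and let $I_m$ be their mutual information conditional on $\mathbf Y_{<m}$. Up to negligible errors, the $\mathbf Y_m$ are uniform and independent, and translation invariance gives
$$
\mathbf H(\mathbf X_{m+1}\mid\mathbf Y_{\le m})\le2\mathbf H(\mathbf X_m\mid\mathbf Y_{\le m})=2\mathbf H(\mathbf X_m\mid\mathbf Y_{<m})-2I_m.
$$
Hence $\sum_m2^{-m}I_m\ll1$. Also $e_m$ is the expectation of
$$
\E_{p\sim2^m}\E_{t\le2^m}(p1_{p\mid n+t}-1)\prod_jF_j(n+t+jp).
$$
For fixed $\mathbf X_m$ and uniform $\mathbf Y_m$, this is an average of $\asymp2^m/m$ independent bounded variables of mean zero. Hoeffding's lemma and the variational formula for relative entropy give $|e_m|^2\ll m2^{-m}I_m$. Thus $\sum_m|e_m|^2/m\ll1$. The sum of $1/m$ over $2^m\in\mc D\cap[\ell^\eta,\ell^{1/2}]$ is as large as we like for small standard $\eta$, and the lemma follows.
\end{proof}

\begin{prop}[Local uniformity]\label{prop:unif}
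If $F$ is invariant and $F\perp\mc M$, then $F\perp\mc Z(H)$ for every scale $H$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:window} assuming Proposition \ref{prop:unif}]
Put $c(r):=\E_n\prod_jF_j(n+jr)$. By Lemma \ref{lem:mean} and multilinearity, it suffices to show that $c(1)=o(1)$ when some $F_{j_0}\perp\mc M$. Invariance, \eqref{eq:dil} and Lemma \ref{lem:entropy} give a scale $P$ with $|c(1)-\E_{p\sim P}c(p)|\le\e+o(1)$.

We finish as in \cite{Tao2,TTodd}. Let $W=\prod_{p\le z}p$ with $z$ standard. By \cite{GTlin,GTmob,GTZ}, for $(a,W)=1$ the function $\frac{\varphi(W)}W\Lambda(Wr+a)-1$ has $U^k$ norm at most $\e_z+o(1)$ on the range $Wr+a\sim P$, where $\e_z\to0$ as $z\to\infty$. By the generalised von Neumann inequality, its correlation with $c(Wr+a)$ is $O_k(\e_z)+o(1)$. It remains to bound the unweighted average of $c(Wr+a)$. Repeated Cauchy--Schwarz bounds this by a constant times a positive power of $[F_{j_0}]_{k,1,CP}$ for some standard $C$, which is $o(1)$ by (U1). Let $z\to\infty$ and $\e\to0$.
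\end{proof}

\section{Passing to longer intervals}\label{sec:lift}
In this section we deduce Proposition \ref{prop:unif} from the following result, which is proved in Section \ref{sec:rigid}.

\begin{prop}[Rigidity under dilation]\label{prop:rigid}
If $P\ge\ell^{200}$ and $H\ge P^{10}$ are scales, then $S_P\mc Z(H)\subseteq\mc M$.
\end{prop}

Call a bounded function $\phi$ \emph{simple} if there are $b\le\ell^{O(1)}$, a scale $H$ and a family $\mc F$ of $\ell^{O(1)}$ bounded sequences such that each $(\phi(n+bi))_{0\le i<H}$ is uniformly within $o(1)$ of a member of $\mc F$. A function that is a local nilsequence along each class modulo $b$, with common data, is simple. Indeed, modulo $\GA$ each polynomial lies in a fixed compact set, and moving it by $H^{-C}$ changes the first $H$ values of the nilsequence by $O(1/H)$ if $C$ is large. There are also only $H^{O(1)}$ choices for the break points.

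\begin{lem}\label{lem:simple}
Let $P$ be a scale and $j$ standard. Put $\nu_j(n):=\E_d\,d1_{d\mid n}$, where $d$ is a product of $j$ independent uniform primes $p\sim P$. If $\phi$ is an average of simple functions, then $\E_n\nu_j\phi=\E_n\phi+o(1)$.
\end{lem}
\begin{proof}
We may assume that $\phi$ is simple. Only $O(1)$ primes $p\sim P$ divide $b$, so we may restrict to $(d,b)=1$. By translation invariance it suffices to show that $\E_n\max_{\psi\in\mc F}|Z_\psi(n)|=o(1)$, where
$$
Z_\psi(n):=\E_d\E_{i<H}\psi(i)(d1_{d\mid n+bi}-1).
$$
Expand $\E_n|Z_\psi|^{2m}$ as an average over $d_1,\ldots,d_{2m}$. A tuple contributes negligibly if some $d_t$ is coprime to all the others. Otherwise at least $2m/(j+1)$ of the numbers $e_t:=(d_t,[d_1,\ldots,d_{t-1}])$ exceed $1$.

Conditional on $n$ modulo $[d_1,\ldots,d_{t-1}]$, the mean of $\E_{i<H}d_t1_{d_t\mid n+bi}$ is at most $1+e_t/H$. So the tuple contributes $O(\prod_t(1+e_t/H))$. Given $d_1,\ldots,d_{t-1}$, the probability that $e_t$ has $a$ prime factors is $O((\log P/P)^a)$. Therefore
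$$
\E_n|Z_\psi|^{2m}\ll(\log P)^{O(1)}\min\{P,H\}^{-2m/(j+1)}.
$$
Sum over $\psi\in\mc F$, with $m$ standard and large.
\end{proof}

By \eqref{eq:dil}, convexity and polynomial approximation of $|z|$, it follows that
\begin{equation}\label{eq:contr}
\|S^j\phi\|_r\le\|\phi\|_r\qquad(\phi\in\mc N(H),\ r=1,2),
\end{equation}
even if $P^j>H$. When $H/P$ is a scale, $S$ thus extends to a map $\mc Z(H)\to\mc Z(H/P)$. Its adjoint $S^*$ takes bounded functions to bounded functions, by the case $r=1$.

\begin{lem}[Lifting inequality]\label{lem:lift}
Let $P\le\ell^{1/2}$ and $H\ge P^2$ be scales, and let $\phi\in\mc Z(H)$ be $1$-bounded. Then $S^*\phi\in\mc Z(HP)$ satisfies $\|S^*\phi\|_2\ge\|S\phi\|_2^2$.
\end{lem}
\begin{proof}
By continuity we may take $\phi$ to be a local nilsequence. Let $\mc F$ be a family of $H^{O(1)}$ of its windows $(\phi(n+i))_{i<H}$ that approximates all of them to within $o(1)$. For $p,q\sim P$ put $u_q(n):=q1_{q\mid n}\phi(n/q)$, $u:=\E_qu_q$ and
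$$
K_p(n):=\max_{\psi\in\mc F}\Big|\E_q1_{q\ne p}\E_{i<H}u_q(n+pi)\overline{\psi(i)}\Big|.
$$
For each $q\ne p$ the inner average has modulus at most $2$. Testing $K_p(pn)$ against the window of $\phi$ at $n$, and using \eqref{eq:dil}, gives
\begin{equation}\label{eq:K}
\E_p\E_nK_p(pn)\ge\E_{p,q}\E_n\phi(pn)\overline{\phi(qn)}-o(1)=\|S\phi\|_2^2-o(1).
\end{equation}

We claim that $K_p(pn)$ may be replaced by $K_p(n)$ here. First replace $\E_q$ by the average over a random sample of $\lceil\sqrt P\rceil$ primes. By Hoeffding's inequality and a union bound over $\mc F$, some sample changes both averages of $K_p$ by $o(1)$. After this change, the array $(K_p(n+a))_{p\sim P,\,0\le a<p}$ is determined up to $o(1)$ by the residues $n\bmod q$ and by $O(1)$ members of $\mc F$ for each sampled $q$. So there are only $\exp(O(\sqrt P\log P))$ arrays to consider.

The residues $-n\bmod p$ are independent and uniform up to a negligible error, because $P\le\ell^{1/2}$. For a fixed array, the mean of the entries $(p,-n\bmod p)$ differs from $\E_p\E_{a<p}$ of the entries by more than $\e$ with probability $O(\exp(-c\e^2P/\log P))$. A union bound over the arrays, followed by averaging over $n$, proves the claim.

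Tile each class modulo $p$ by progressions of length $H$, with a suitable offset. On each tile choose a maximising $\psi$ and adjust its phase. This produces $1$-bounded functions $\Psi_p$, which are local nilsequences at scale $H$ along the classes modulo $p$, such that $\Psi:=\E_p\Psi_p$ satisfies
\begin{equation}\label{eq:uPsi}
\mathrm{Re}\,\E_nu\overline\Psi\ge\|S\phi\|_2^2-o(1).
\end{equation}

Next we show that $\Psi\in\mc Z(HP)$. Let $v\perp\mc Z(HP)$ be $1$-bounded, and put $Q_p:=\{pi:|i|\le H\}$. We use the qualitative Bessel inequality of Tao and Ziegler \cite[\S1.5]{TZ}:
$$
\E_{p,p'}\|v\|_{U^{2d-1}_{\e Q_p+\e Q_{p'}}}\le\e\quad\Longrightarrow\quad\E_p\|v\|_{U^d_{Q_p}}\le c_d(\e),
$$
where $c_d(\e)\to0$ as $\e\to0$. Here $U^d_Q$ is the Gowers norm with differences in the multiset $Q-Q$, and $\e Q_p=\{pi:|i|\le\e H\}$. (To obtain an exactly measure-preserving shift, close up blocks of length $X^{1/2}$ into cycles.) For $p\ne p'$, the multiset $\e Q_p+\e Q_{p'}$ has density $O_\e(1/HP)$ on an interval of length $O(HP)$. So (U1) verifies the hypothesis for every standard $\e$ and $d$. Since $[v]_{d,p,H}^2\ll\|v\|_{U^{d+1}_{Q_p}}^{2^{d+1}}$, (U2) gives $\langle v,\Psi_p\rangle=0$ for almost all $p$. Hence $\langle v,\Psi\rangle=0$. Taking $v$ proportional to $\Psi$ minus its projection on $\mc Z(HP)$ shows that $\Psi\in\mc Z(HP)$.

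Finally, choose a $1$-bounded local nilsequence $\Psi'$ at scale $HP$ with $\|\Psi-\Psi'\|_2\le\e$. Each product $(\Psi_p-\Psi')\overline{(\Psi_{p'}-\Psi')}$ is simple, with $b=pp'$. So $\E_n\nu_1|\Psi-\Psi'|^2\le\e^2+o(1)$ by Lemma \ref{lem:simple}. As $|u|\le\nu_1$, we may replace $\Psi$ by $\Psi'$ in \eqref{eq:uPsi} at a cost of $\e$. The left side then becomes $\mathrm{Re}\langle\phi,S\Psi'\rangle\le\|S^*\phi\|_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unif} assuming Proposition \ref{prop:rigid}]
Suppose that $\langle F,\phi\rangle\ne0$ with $\phi\in\mc N(H)$. For small standard $\eta$, let $A_1$ and $A_2$ be the averages of $\E_{p\sim P}p1_{p\mid n}$, with weights proportional to $1/\log P$, over
$$
P\in\mc D\cap[\ell^\eta,\min\{H,\ell\}^{1/2}]\qquad\text{and}\qquad P\in\mc D\cap[\ell^{200},\ell^{1/\eta}]
$$
respectively. A variance computation gives $\E_n|A_t-1|^2\ll1/\log(1/\eta)$ for $t=1,2$. We fix $\eta$ so small that $\langle FA_1A_2,\phi\rangle\ne0$. The function $FA_2$ is unchanged by dilation by the primes occurring in $A_1$. Hence $\langle FA_2,S\phi\rangle\ne0$, where $S=S_P$ for some $P$ in the first range.

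Let $b_0$ be the projection of $FA_2$ on $\mc Z(H/P)$. It is bounded, because Lemma \ref{lem:simple} gives $|\langle FA_2,\psi\rangle|\ll\|\psi\|_1$ for $\psi\in\mc N(H/P)$. Put $b_j:=(S^*)^jb_0\in\mc Z(HP^{j-1})$. These functions are bounded, and $b_1\ne0$. If $b_j\ne0$ with $j\ge1$, then $\langle Sb_j,b_{j-1}\rangle=\|b_j\|_2^2\ne0$, so $b_{j+1}\ne0$ by Lemma \ref{lem:lift}.

Choose a standard $j$ with $HP^{j-1}\ge\ell^{10/\eta}$. There is then $\psi\in\mc N(HP^{j-1})$ with $\langle FA_2,S^j\psi\rangle\ne0$. Expanding $A_2$ and using invariance, we find $P'$ in the second range with
$$
\langle F,S^jS_{P'}\psi\rangle\ne0.
$$
By Proposition \ref{prop:rigid}, $S_{P'}\psi$ is an $L^2$-limit of functions $\mu(n)=\Psi(\log n,\,n\bmod Q)$. Each $\mu$ is within $o(1)$ of a step function, so \eqref{eq:contr} applies to $S_{P'}\psi-\mu$. Since $S^j\mu\in\mc M$, we get $S^jS_{P'}\psi\in\mc M$. This contradicts $F\perp\mc M$.
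\end{proof}

\section{Rigidity under dilation: the proof of Proposition \ref{prop:rigid}}\label{sec:rigid}
Fix $P$ and $H$ as in the proposition. In this section $p,p',q,q'$ denote primes in $(P,2P]$, and $R$ is the number of such primes.

\subsection{Expansion}
Let $\Psi$ be a function on $\mb R\times(\mb Z/Q\mb Z)^\times$, extended by zero to non-units. This space carries Lebesgue measure times uniform probability measure. Put
$$
S\Psi(y,a):=\E_p\Psi(y+\log p,pa),\qquad\bar S\Psi(y):=\E_a\int\Psi(y+\log u,a)\,d\mu(u),
$$
where $\mu$ is the probability measure on $[P,2P]$ proportional to $du/\log u$.

\begin{lem}\label{lem:mix}
Suppose that $Q\le e^{\ell^2}$, and that each $\Psi(\cdot,a)$ is compactly supported with total variation at most $e^{2\ell^2}$. Then
$\|S\Psi-\bar S\Psi\|_{L^2}\le P^{-1/20}\|\Psi\|_{L^2}+e^{-\ell^3/3}$.
\end{lem}
\begin{proof}
By \cite{QRH} and the explicit formula, for every character $\chi$ modulo $Q$,
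$$
\sum_{n\le x}\Lambda(n)\chi(n)n^{it}=1_{\chi=\chi_0}\frac{x^{1+it}}{1+it}+O\big(x^{9/10}\log^2(Q(|t|+2))\big).
$$
For $|t|\le e^{\ell^3}$, the Fourier multiplier of $S-\bar S$ is therefore $O(P^{-1/10}\ell^6)$. The remaining frequencies carry squared norm $O(e^{4\ell^2-\ell^3})$. Apply Plancherel's theorem.
\end{proof}

\begin{lem}\label{lem:step}
Let $\psi$ be a step function at scale $H$. Then $S\psi\in\mc M$. Moreover, let $X\le Y\le X\ell^{\sqrt w}$, and let $|T|\le e^{\ell^2}$ be such that $|T|H/PY$ is unlimited. Then $S(n^{iT}\psi)$ has mean square $o(1)$ on $(Y,2Y]$.
\end{lem}
\begin{proof}
Let $Q$ be the modulus of $\psi$. Write $\psi(x;c)$ for its value on the class $c$ in the interval containing $x$. For fixed $c$, apply Lemma \ref{lem:mix} to $\Psi(y,a)=e^{iTy}\psi(e^y;ca)$, restricted to $PY<e^y\le4PY$. We have $S(n^{iT}\psi)(n)=S\Psi(\log n,a)$ for $n\equiv ca$. After removing the factor $n^{iT}$, this has bounded variation on each interval of length $H/P$ in $n$. So sums over $n$ may be replaced by integrals. If $T=0$, then $\bar S\Psi$ is $O(1)$-Lipschitz and is given by a formula independent of $Y$. In the other case, integrating over each step gives $\bar S\Psi\ll PY/(H|T|)=o(1)$.
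\end{proof}

\subsection{Irreducible nilsequences}
Let $I$ be an interval of unlimited length. Call $g$ \emph{irrational} on $I$ if there is no non-zero standard homomorphism $\eta:G\to\mb R$, with $\eta(\Gamma)\subseteq\mb Z$, for which $\eta\circ g$ is an integer-valued polynomial plus a polynomial bounded on $I$. We use two results of Green and Tao \cite[Thms.~1.19, 2.9]{GTnil}, in their limit form (cf.\ \cite[App.~D]{GTZ}).
\begin{enumerate}
\item[(G1)] An irrational $g$ equidistributes, modulo any standard lattice commensurable with $\Gamma$, on each subprogression of $I$ of relative density $\gg1$.
\item[(G2)] Every $g$ factors as $\e g'\gamma$ in $\GG$. Here $\e$ is bounded on $I$, $g'$ is irrational in a standard connected rational subgroup, and the coefficients of $\gamma$ have a standard common denominator.
\end{enumerate}
For a given denominator, the sequences $\gamma(n)\Gamma$ have a standard common period and are finite in number.

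Call $\psi(n)\Phi(g_I(n)\Gamma)$ \emph{irreducible} if $\psi$ is a step function, $g_I$ is irrational on each $I$ where $\psi\not\equiv0$, the centre $Z$ of $G$ is one-dimensional, and $\Phi$ transforms under $Z$ by a non-trivial character.

\begin{lem}\label{lem:irred}
Step functions and irreducible functions at scale $H$ span a dense subspace of $\mc Z(H)$.
\end{lem}
\begin{proof}
We approximate $\psi\,\Phi(g_I\Gamma)$ by induction on $\dim G$. Intervals of length $o(H)$ have measure zero. If $g_I$ is not irrational, then (G2) gives a proper subgroup $G'$. By countable additivity, after discarding a set of small measure, only finitely many subgroups, bounds and denominators occur, each on an internal set of intervals. On short subprogressions we may then replace $\e$ by a standard constant $\e_0$, and $\gamma\Gamma$ by a standard rational point $\gamma_0\Gamma$. The result $\Phi(\e_0g'\gamma_0\Gamma)$ is a nilsequence on $G'/(G'\cap\gamma_0\Gamma\gamma_0^{-1})$, so induction applies.

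On the remaining intervals, approximate $\Phi$ by a finite Fourier series along $Z/(Z\cap\Gamma)$. A component whose character has a kernel of positive dimension descends to a smaller quotient. The other components are irreducible.
\end{proof}

The next lemma is a form of the large sieve for nilsequences in \cite{MRTTZ}.

\begin{lem}\label{lem:goursat}
Let $G,\Phi$ be as in the definition of irreducibility, and let $g_1,g_2$ be irrational on $I$. Suppose that $\Phi(g_1\Gamma)$ and $\Phi(g_2\Gamma)$ have correlation $\gg1$ on a subprogression of relative density $\gg1$. Then $g_1=\e\,\alpha(g_2)\gamma$, where $\alpha$ is a standard rational automorphism of $G$ and $\e,\gamma$ are as in (G2).
\end{lem}
\begin{proof}
Apply (G2) to $(g_1,g_2)$, obtaining $G'\le G\times G$. By irrationality, $G'$ projects onto both factors. Its intersection with either factor is thus connected and normal, and so contains $Z$ if it is non-trivial. In that case (G1), applied on short subprogressions, shows that the correlation is $o(1)$. Hence $G'$ is the graph of an automorphism, and the claim follows by rearranging.
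\end{proof}

By Lemmas \ref{lem:step} and \ref{lem:irred}, it remains to show the following: if $\phi$ is irreducible and $X\le Y\le X\ell^{\sqrt w}$, then $S\phi$ has mean square $o(1)$ on $(Y,2Y]$.

Fix $Y$ and a small standard $\e_1>0$. Put $\rho:=\e_1H/PY$ and $N:=1/\rho$, and define \emph{cells} $C_v:=[e^{v\rho},e^{(v+1)\rho})$ for $v\in\mb Z$. There are $O(N)$ cells meeting $(PY,4PY]$. For a set $B$ of these, let $\phi_B$ be the restriction of $\phi$ to their union. By Cauchy--Schwarz, $S\phi_B$ has mean square $O(|B|/N)$. We may therefore discard the $O(\e_1N)$ cells that meet two intervals of the partition, and the cells on which $\phi$ vanishes. Each cell $v$ of the remaining set $W$ carries a polynomial $g_v$ that is irrational on $C_v$. Multiplying by $\GA$, we take its coefficients to be bounded.

\begin{prop}\label{prop:key}
Let $W'\subseteq W$, and suppose that $S\phi_{W'}$ has mean square $\gg1$ on $(Y,2Y]$. Then there are $V\subseteq W'$ with $|V|\gg N$, and $T$ as in Lemma \ref{lem:step}, such that $n^{-iT}\phi_V$ is a uniform limit of step functions.
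\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:rigid} assuming Proposition \ref{prop:key}]
Call $B\subseteq W$ negligible if $S\phi_{B'}$ has mean square $o(1)$ for every $B'\subseteq B$. Finite unions of negligible sets are negligible. By saturation and the bound $O(|B|/N)$ above, there is a negligible $B$ of maximal Loeb measure. If $S\phi_{W\setminus B}$ had mean square $\gg1$, then Proposition \ref{prop:key} and Lemma \ref{lem:step} would give a negligible subset of $W\setminus B$ of positive measure. This is impossible. Now let $\e_1\to0$.
\end{proof}

The rest of this section proves Proposition \ref{prop:key}.

\subsection{A graph of relations}
Write $D_rg(t):=g(rt)$. The set $qC_u$ lies in the two cells $u+\lfloor\rho^{-1}\log q\rfloor+\{0,1\}$. Accordingly $S\phi_{W'}$ splits into two parts, one of which has mean square $\gg1$. Let $u+\sigma_q$ denote the cell used in that part.

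Fix a right-invariant Riemannian metric $d$ on $G$, and define a metric on $\GG/\GA$ by
$$
d_v(g,g'):=\inf_{\gamma\in\GA}\sup_{t\in C_v}d(g(t),g'(t)\gamma(t)).
$$
Let $\kappa>0$ be standard and small in terms of $G,\Gamma,s$. We say that $g\approx g'$ \emph{at $v$} if $d_v(g,g')\le C\kappa$, where $C$ depends only on $G,\Gamma,s$ and may change from one occurrence to the next. Other implied constants may depend on $\kappa$.

A polynomial that is small on one cell is small on the neighbouring cells. So $g\approx g'$ at $v$ implies $D_qg\approx D_qg'$ at $v-\sigma_q$. Rescaling $C_v$ to $[0,1]$ also shows that a ball of radius $C\kappa$ is covered by $O(1)$ balls of radius $\kappa$.

An \emph{edge} from $v$ to $v':=v-\sigma_q+\sigma_{q'}$ is a triple $e=(v,q,q')$, with $v,v'\in W'$ and $q\ne q'$, satisfying two conditions. First, the fractional parts of $\rho^{-1}\log q$ and $\rho^{-1}\log q'$ differ by at most $1/2$. Second,
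\begin{equation}\label{eq:edge}
D_qg_v=\e_e\,(D_{q'}g_{v'})\,\gamma_e,\qquad\gamma_e\in\GA,\qquad d(\e_e,1)\le\kappa\text{ on }C_{v-\sigma_q}.
\end{equation}
The reverse of an edge is an edge. The interval $J_e:=q^{-1}C_v\cap q'^{-1}C_{v'}$ has logarithmic length at least $\rho/2$.

\begin{lem}
There are $\gg NR^2$ edges.
\end{lem}
\begin{proof}
For each $v$, a given $\eta$ can witness the failure of irrationality of $D_qg_v$ on $q^{-1}C_v$ for at most one $q$. Indeed, suppose that $\eta\circ g_v(t)$ is within $O(1)$ of both $\gamma(t/q)$ and $\gamma'(t/q')$ on $C_v$, with $\gamma,\gamma'$ integer-valued. Then $\gamma(q't)-\gamma'(qt)$ is integer-valued and bounded on an unlimited interval, hence constant. So the coefficients of $\gamma(t/q)$ have a standard denominator, contradicting the irrationality of $g_v$. By countable additivity, $D_qg_{u+\sigma_q}$ is irrational on $C_u$ for almost all $(u,q)$.

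Now expand the mean square and apply Lemma \ref{lem:goursat}. For $\gg NR^2$ triples $(u,q,q_0)$, with both cells in $W'$, we get
$$
D_qg_{u+\sigma_q}=\e\,\alpha(D_{q_0}g_{u+\sigma_{q_0}})\gamma .
$$
By countable additivity we may fix $\alpha$, the bound for $\e$ on $C_u$ and the denominator of $\gamma$. For each of $\gg N$ cells $u$, fix a $q_0$ that occurs with $\gg R$ primes $q$. Sort these $q$ into $O(1)$ classes according to $\gamma\GA$, to $\e$ up to distance $\kappa$, and to the half of $[0,1)$ containing the fractional part of $\rho^{-1}\log q$. Any two primes in one class give an edge.
\end{proof}

Let $e(B,B')$ count the edges from $B$ to $B'$. Lemma \ref{lem:mix}, applied to unions of cells, gives
\begin{equation}\label{eq:mixing}
e(B,B')\ll R^2\big(|B||B'|/N+P^{-1/20}(|B||B'|)^{1/2}\big).
\end{equation}

\begin{lem}\label{lem:expander}
Given a symmetric set of $\gg NR^2$ edges, there is a set $V$ of $\gg N$ cells such that, counting only these edges,
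$$
e(B,V\setminus B)\gg R^2|B||V\setminus B|/N\qquad(B\subseteq V).
$$
In particular, the graph on $V$ has minimum degree $\gg R^2$ and diameter $O(\ell)$.
\end{lem}
\begin{proof}
Choose $V$ to maximise $c:=e(V,V)/(|V|+|V|^2/N)$. Then $c\gg R^2$, so $|V|\gg N$ by \eqref{eq:mixing}. Applying maximality to $B$ and $V\setminus B$ gives $e(B,V\setminus B)\ge c|B||V\setminus B|/N$. As degrees are at most $R^2$, balls grow geometrically until they contain half of $V$.
\end{proof}

\begin{lem}[Locally constant functions have a large level set]\label{lem:level}
Let $\mc E$ be a set of $\gg NR^2$ edges, and let $Q\le e^{\ell^2}$. Let $\Theta(x,a)$ be defined for $x$ in a union of cells of $W$ and $a\in(\mb Z/Q\mb Z)^\times$, and be piecewise constant in $x$ with at most $e^{\ell^2}$ pieces. Suppose that
$$
\Theta(qt,qa)=\Theta(q't,q'a)
$$
for a proportion $\gg1$ of the triples $(e,t,a)$ with $e=(v,q,q')\in\mc E$ and $t\in J_e$. Then a single value is taken by both sides for a proportion $\gg1$ of the triples. Its level set has measure $\gg1$ in the variables $(\log x,a)$.
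\end{lem}
\begin{proof}
By Lemma \ref{lem:mix}, a level set $B$ of measure $\beta$ accounts for a proportion
$$
\ll\|S1_B\|_{L^2}^2\ll\beta^2+P^{-1/10}\beta+e^{-\ell^3/2}.
$$
So the level sets with $\beta\le\e$ together account for $O(\e)+o(1)$, and there are only $O(1/\e)$ others.
\end{proof}

We shall also apply this to vector-valued functions whose two sides agree up to $O(\tau)$. Rounding to a suitably translated grid of mesh $O(\tau)$ gives the conclusion up to $O(\tau)$, provided the rounded function has at most $e^{\ell^2}$ pieces.

\subsection{Compatible roots}
We begin with two elementary facts.
\begin{enumerate}
\item[(F1)] Suppose that $g=\e g\delta$, where $\delta(a\mb Z)\subseteq\Gamma$ and $d(\e,1)\le C\kappa$ at an unlimited number of multiples of $a$. Then $\delta=1$.
\item[(F2)] Suppose that $a,b$ are coprime, have no standard prime factor, and $\delta(a\mb Z)\cup\delta(b\mb Z)\subseteq\Gamma$. Then $\delta\in\GA$.
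\end{enumerate}
For (F1), the compact space $G/\Gamma$ has positive injectivity radius, so the polynomial $\delta$ equals $1$ at each of these multiples. For (F2), the coefficients of $\delta$ have a standard denominator. So $\delta(n)\Gamma$ has a standard period, which is coprime to $a$.

\begin{lem}\label{lem:cycle}
Let $m\in\{2,4\}$, let $p_1,\ldots,p_m\sim P$ be distinct, and let $C_y$ have length $\gg H/P$. Suppose that $\lambda_i\in\GG$ and $D_{p_i}\lambda_i\approx D_{p_i}\lambda_{i+1}$ at $y-\sigma_{p_i}$ for all $i\bmod m$. Then $\lambda_1\approx\cdots\approx\lambda_m$ at $y$.
\end{lem}
\begin{proof}
Write $\lambda_{i+1}=\e_i\lambda_i\delta_i$, with $\e_i$ small on $C_y$ and $\delta_i(p_i\mb Z)\subseteq\Gamma$. By (F1) with $a=p_1\cdots p_m$, we have $\delta_1\cdots\delta_m=1$. So $\delta_i$ also takes values in $\Gamma$ at the multiples of $a/p_i$, and $\delta_i\in\GA$ by (F2).
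\end{proof}

Apply Lemma \ref{lem:expander} to the set of all edges, and work from now on in the graph on $V$. A \emph{$p$-root} of $v\in V$ is a point
$$
\lambda=D_p^{-1}(g_v\beta)\GA,\qquad\beta\in\GA/D_p\GA.
$$
We regard it as located at the cell $v+\sigma_p$. For $q\ne p$, the map $D_q$ is injective on the finite set $\GA/D_p\GA$ by (F2), and is therefore bijective. So an edge $e=(v,q,q')$ with $p\ne q,q'$ \emph{matches} the $p$-roots of $v$ bijectively with those of $v'$, by the rule
\begin{equation}\label{eq:match}
\gamma_eD_q\beta=D_{q'}\beta'\quad\text{in }\GA/D_p\GA.
\end{equation}
By \eqref{eq:edge} and (F1), two roots are matched if and only if $D_q\lambda\approx D_{q'}\lambda'$.

\begin{lem}[Gluing]\label{lem:glue}
Fix a cell $y$ and a standard $\theta>0$. Let $\mc C$ be a list of pairs $(q,z)$, with $z\in\GG$, in which every $q\sim P$ occurs equally often. Say that $\lambda$ meets $(q,z)$ if $D_q\lambda\approx z$ at $y-\sigma_q$. Let $\mc A$ be a set of primes $p$ for which at least $\theta|\mc C|$ pairs are each met by some $p$-root of $y-\sigma_p$. Then there are $O(1)$ balls of $d_y$-radius $\kappa$ whose union contains a $p$-root of $y-\sigma_p$ for all but $O(1)$ of the $p\in\mc A$.
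\end{lem}
\begin{proof}
Among any $\lceil2/\theta\rceil$ subsets of density at least $\theta$, two have an intersection of density at least $\theta^2/2$. So all but $O(1)$ of the $p\in\mc A$ share $\theta^2|\mc C|/2$ pairs with some $p'\ne p$.

Take two shared pairs $(q,z)$ and $(q',z')$ with $p,p',q,q'$ distinct. The four roots meeting them satisfy the hypothesis of Lemma \ref{lem:cycle}, with the primes $q,p',q',p$, and so they are close. Keeping the first pair fixed, we find a single $p$-root that meets at least $\theta^2|\mc C|/3$ pairs, with a larger constant in $\approx$.

Among any sufficiently large bounded number of such roots, two meet common pairs with two different values of $q$. These two are close, by Lemma \ref{lem:cycle} with $m=2$. Hence all such roots lie in $O(1)$ balls of radius $C\kappa$, and so in $O(1)$ balls of radius $\kappa$.
\end{proof}

\begin{lem}\label{lem:roots}
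For $\gg R$ primes $p$, one can choose a $p$-root of each $v\in V$ so that the chosen roots are matched along all but $O(NR^2P^{-1/10})$ edges.
\end{lem}
\begin{proof}
Consider sets $V_p\subseteq V$, with one $p$-root chosen for each $v\in V_p$. Call this choice \emph{tight} if, at each cell $y$, the chosen roots lie in $O(1)$ balls of radius $\kappa$.

We first construct a tight choice. Given an edge $e=(v,q,p)$, take $\beta$ with $\gamma_eD_q\beta\in D_p\GA$. The resulting $p$-root of $v$ is located at $y=v+\sigma_p$ and meets $(q,g_{y-\sigma_q})$. Lemma \ref{lem:glue}, with these pairs as $q$ varies, gives a tight choice with $\sum_p|V_p|\gg NR$. (Put $g_v=1$ for $v\notin W$.) We keep $\gg R$ primes with $|V_p|\gg N$.

Next we enlarge a tight choice. Suppose that $K$ balls are used at each cell. At $y$, list the $KR^2$ pairs $(q,D_{q'}z)$, where $z$ runs over the centres at $y-\sigma_q+\sigma_{q'}$. Each edge $(v,q,q')$ from $v=y-\sigma_p$ into $V_p$, with $q,q'\ne p$, gives by matching a $p$-root of $v$ that meets one of these pairs. So for any standard $\theta>0$, Lemma \ref{lem:glue} lets us add to $V_p$ all vertices with at least $\theta R^2$ edges into $V_p$, and remain tight. There are $O(N)$ exceptional pairs $(v,p)$. We discard the $O(R^{1/2})$ primes having more than $NR^{-1/2}$ exceptions.

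By Lemma \ref{lem:expander}, we may fix $\theta$ so that all degrees are at least $2\theta R^2$ and $e(V\setminus V_p,V_p)\ge2\theta R^2|V\setminus V_p|$ at every stage. Apart from the exceptions, each enlargement then absorbs a proportion $\theta$ of $V\setminus V_p$. After a standard number of steps, $B:=V\setminus V_p$ has size at most $\e N$, for any prescribed standard $\e>0$. Let $B'\subseteq B$ consist of the vertices not eligible for the next step. Then $e(B',B)\ge\theta R^2|B'|$. For small $\e$, \eqref{eq:mixing} gives $|B'|\ll NP^{-1/10}$. One more step thus yields $|V\setminus V_p|\ll NP^{-1/10}$.

Finally, tightness forces matching. Fix $y,q,q'$, a centre $z$ at $y$, and a centre $z'$ at $y-\sigma_q+\sigma_{q'}$. Consider the primes $p\ne q,q'$ for which $(y-\sigma_p,q,q')$ is an edge whose two chosen $p$-roots lie in the balls about $z$ and $z'$. For each of them $D_pD_qz\approx D_pD_{q'}z'$. If there are two such primes, then Lemma \ref{lem:cycle} gives $D_qz\approx D_{q'}z'$, and the roots are matched for all of them. So there are $O(NR^2)$ mismatches in total, and $O(NR)$ for most of the retained $p$. Choose the roots on $V\setminus V_p$ arbitrarily.
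\end{proof}

\subsection{Removing the rational part}
The \emph{height} of a rational polynomial is the largest numerator or denominator among its coefficients.

\begin{lem}\label{lem:rational}
There are a set $\mc E$ of $\gg NR^2$ edges and rational polynomials $h_v\in\GG$, of height $\exp(O(\ell\log\ell))$ and with $h_v(0)=1$, such that
\begin{equation}\label{eq:cocycle}
D_{q'}h_{v'}=\gamma_e\,(D_qh_v)\,\gamma_e(0)^{-1}\qquad\text{for all }e=(v,q,q')\in\mc E.
\end{equation}
\end{lem}
\begin{proof}
Let $\mc P$ consist of $\lceil\ell^2\rceil$ of the primes from Lemma \ref{lem:roots}. Delete the edges that use a prime of $\mc P$, or along which the roots are unmatched for some $p\in\mc P$. This removes $o(NR^2)$ edges. Apply Lemma \ref{lem:expander} to the rest, and let $\mc E$ be the edge set of the resulting graph.

For $p\in\mc P$, every element of $D_p\GA$ is congruent modulo $p$ to a constant. So by \eqref{eq:match}, the polynomials $\beta_v\beta_v(0)^{-1}$ formed from the chosen $p$-roots solve the system \eqref{eq:cocycle} modulo $p$.

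Equation \eqref{eq:cocycle} determines $h_{v'}$ from $h_v$. Along a walk, these maps compose to
\begin{equation}\label{eq:hol}
h\longmapsto\delta\,(D_rh)\,\delta(0)^{-1},
\end{equation}
where $r$ is the product of the ratios $q/q'$ and $\delta$ is a product of dilates of the $\gamma_e$. By \eqref{eq:edge}, the coefficients of $\gamma_e$ are $X^{O(1)}$. For a walk of length $O(\ell)$, the factors of $\delta$ have a common denominator $P^{O(\ell)}$. Since $G$ is nilpotent, $r$ and $\delta$ then have height $\exp(O(\ell\log\ell))$.

Fix a root vertex $v_0$ and a spanning tree of depth $O(\ell)$. Some cycle formed by the tree and one edge has $r\ne1$. Otherwise the ratio of a walk from $v_0$ would depend only on its endpoint. But the walks of length $m=\lceil\ell\rceil$ that use distinct primes give at least $(cR^2)^m/m!^2>X^2$ different ratios, and there are fewer vertices than this.

For such a cycle, consider \eqref{eq:hol} on the polynomials with $h(0)=1$. In coordinates ordered by the lower central series it is triangular. Each coordinate of the coefficient of $t^j$ is multiplied by $r^j$, and a polynomial in the earlier coordinates is added. So there is a unique fixed point $h_{v_0}$, which is rational of height $\exp(O(\ell\log\ell))$. For all but $O(\ell)$ primes $p\in\mc P$, the numbers $r^j-1$ are units modulo $p$, and the fixed point is also unique modulo $p$.

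Define the other $h_v$ by transport along the tree. For each of these primes they are congruent to the solution found above. So for every edge, the two sides of \eqref{eq:cocycle} are congruent modulo at least $\ell^2/2$ primes. In view of their heights, they are equal.
\end{proof}

\subsection{Completing the proof of Proposition \ref{prop:key}}
Put $g_v^*:=g_vh_v$. By \eqref{eq:edge} and \eqref{eq:cocycle},
\begin{equation}\label{eq:real}
g_v^*(qt)=\e_e(t)\,g_{v'}^*(q't)\,\gamma_e(0)\qquad(e\in\mc E).
\end{equation}
A bar will denote projection to $G/[G,G]=\mb R^m$, in which $\Gamma$ has image $\mb Z^m$. We apply Lemma \ref{lem:level} a bounded number of times, each time keeping $\gg NR^2$ edges and their endpoints. The bound on the number of pieces always follows from the height bound for $h_v$.

\medskip\noindent\underline{Step 1: the $\bar h_v$ have bounded denominators.}
Fix $1\le j\le s$ and a coordinate of $\mb R^m$. Let $\alpha_v\in\mb Q/\mb Z$ be $s!$ times the corresponding coefficient of $t^j$ in $\bar h_v$, and let $Q_v$ be its order. By \eqref{eq:cocycle}, $q^j\alpha_v=q'^j\alpha_{v'}$. Only $O(\ell)$ primes $q$ divide $Q_v$, so $Q_v=Q_{v'}$ on almost all edges. By Lemma \ref{lem:level} we may assume that all $Q_v$ equal one number $Q$.

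Now apply the same lemma to $\Theta(x,a):=a^j\alpha_v$ for $x\in C_v$. The congruence $a^j\equiv1\pmod Q$ has $O(Q^{1/2})$ solutions, so the level sets have measure $O(Q^{1/2}/\varphi(Q))$. Hence $Q$ is bounded. We repeat this for each $j$ and each coordinate.

\medskip\noindent\underline{Step 2: the horizontal derivative is constant.}
Define the $\mf g$-valued polynomial $\Omega_v(x):=\rho x\,(g_v^*)'(x)g_v^*(x)^{-1}$. Differentiating \eqref{eq:real}, and using Markov's inequality for $\e_e$, gives
\begin{equation}\label{eq:Ad}
\Omega_v(qt)=\mathrm{Ad}(\e_e(t))\,\Omega_{v'}(q't)+O(1)\qquad(t\in J_e).
\end{equation}
In particular $\bar\Omega_v(qt)=\bar\Omega_{v'}(q't)+O(1)$. A polynomial that is bounded on a proportion $\gg1$ of a cell is bounded on the whole cell. So by Lemma \ref{lem:level} we may assume that $\bar\Omega_v=\xi+O(1)$ on $C_v$, for a single $\xi\in\mb R^m$. This says that
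\begin{equation}\label{eq:log}
\bar g_v^*(x)-\rho^{-1}\xi\log x\quad\text{has derivative }O(1/|C_v|)\text{ on }C_v.
\end{equation}
By Step 1 and the irrationality of $g_v$, the number $|\eta\cdot\xi|$ is unlimited for every standard non-zero $\eta\in\mb Z^m$. By Weyl's criterion, $\bar g_v^*(x)$ is then equidistributed modulo $\mb Z^m$ as the real variable $x$ ranges over any subinterval of $C_v$ of relative length $\gg1$.

\medskip\noindent\underline{Step 3: $G$ is abelian.}
Suppose not. Take a rational linear form $\zeta$ on $\mf g$ that vanishes on $\mf g_3$ but not on $\mf g_2$. Then $B(\bar x,\bar y):=\zeta([x,y])$ is a non-zero rational bilinear form on $\mb R^m$. Write $B(x,\xi)=\Xi\,\mathbf u\cdot x$ with $\mathbf u$ a unit vector and $\Xi>0$. By Step 2, $\Xi$ is unlimited. With $z_v:=\zeta(\Omega_v)/\Xi$, equation \eqref{eq:Ad} gives
$$
z_v(qt)-z_{v'}(q't)=\mathbf u\cdot\bar\e_e(t)+O(1/\Xi).
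$$
As in Step 2, we may assume that $z_v$ is within $O(1)$ of a constant on $C_v$. Its derivative there is then $O(1/|C_v|)$.

By \eqref{eq:real}, $\bar g_v^*(qt)-\bar g_{v'}^*(q't)\equiv\bar\e_e(t)\pmod{\mb Z^m}$. As $\kappa$ is small, we can choose a shift $\vartheta\in\mb R^m$ such that, for at least half of the pairs $(e,t)$, the fractional parts of the two shifted points differ by exactly $\bar\e_e(t)$. For these pairs, the function
$$
\Theta(x):=z_v(x)-\mathbf u\cdot\{\bar g_v^*(x)+\vartheta\}\qquad(x\in C_v)
$$
satisfies $\Theta(qt)=\Theta(q't)+O(1/\Xi)$. By Lemma \ref{lem:level}, $\Theta$ is within $o(1)$ of a constant on a proportion $\gg1$ of some cell.

Now divide that cell into pieces of standard relative length $\e$. On each piece $z_v$ varies by $O(\e)$, while the fractional part equidistributes in $[0,1)^m$. So the proportion in question is $O(\e)$. For small $\e$ this is a contradiction.

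\medskip\noindent\underline{Step 4: conclusion.}
The centre of $G$ is one-dimensional, so $G/\Gamma=\mb R/\mb Z$ and $\Phi(x)=ce^{2\pi i\eta x}$ for a standard integer $\eta\ne0$. Put $T:=2\pi\eta\xi/\rho$. Then $|T|\le e^{\ell^2}$, and $|T|\rho$ is unlimited. We have $g_v=g_v^*-h_v$, and $h_v\bmod1$ has a bounded period by Step 1. So \eqref{eq:log} shows that, on the $\gg N$ retained cells, $n^{-iT}\phi(n)$ is a uniform limit of step functions. This proves Proposition \ref{prop:key}, and with it Theorem \ref{thm:window}. \qed

\section{Proofs of Theorem \ref{thm:class} and Corollary \ref{cor}}\label{sec:fin}
\begin{proof}[Proof of Theorem \ref{thm:class}]
After Section \ref{sec:counter} it remains to prove (a), which also gives sufficiency in (c). By Theorem \ref{thm:equi} we may assume that $g=\log f$ satisfies \eqref{eq:fc}. Put $h:=g-\lambda\log$. We extend the congruence construction of \cite[\S5]{Man}.

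First, for every $C$ there are pairwise coprime $q_1,\ldots,q_k$ whose values under $h$ differ pairwise by at least $C$. If $h$ is unbounded on the integers coprime to each $Q$, choose them one at a time. Otherwise take a squarefree $Q$ with the fewest prime factors such that $h$ is bounded on the integers coprime to $Q$. It has at least $b(f)\ge k-1$ prime factors. By minimality, $h$ is unbounded on the powers of each of them. So we may take $1$ together with suitable powers of $k-1$ of these primes.

Remove from each $q_j$ the factors $p^\nu\|q_j$ with $p^\nu\le k$, which changes $h(q_j)$ by $O_{h,k}(1)$. Relabel so that $h(q_{\pi(1)})<\cdots<h(q_{\pi(k)})$. Let $y\ge k+q_1\cdots q_k$ be large. For each $p\le y$, require $p^\nu\|n+j$ if $p^\nu\|q_j$ with $\nu\ge1$, and require $p^k\mid n$ if $p\nmid q_1\cdots q_k$. These conditions hold on a residue class to a modulus $M$ with no prime factor above $y$. On this class, any other $p^\nu\|n+j$ with $p\le y$ satisfies $p^\nu\le k$. Thus
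\begin{equation}\label{eq:small}
h(n+j)=h(q_j)+h_y(n+j)+O_{h,k}(1),\qquad h_y(n):=\sum_{p^\nu\|n,\ p>y}h(p^\nu).
\end{equation}

Let $y<z\le\infty$, with $h_\infty=0$. Discard the multiples of $p^2$ for $p>y$, and of the primes $p>y$ with $|h(p)|>1$, and apply the Tur\'an--Kubilius inequality. This shows that $h_y-h_z$ is within $1/4$ of a constant on all but $(\e(y)+o(1))x$ integers up to $x$. By \eqref{eq:fc} we have $\e(y)\to0$ as $y\to\infty$, uniformly in $z$. For finite $z$, the Chinese remainder theorem gives the same bound relative to any class modulo $M$.

Choose $y$ with $k\e(y)\le1/4$, and then $z$ with $k\e(z)\le1/(4M)$. Splitting $h_y=(h_y-h_z)+h_z$, we find a subset of our class, of lower density at least $1/(2M)$, on which the values $h_y(n+j)$ differ by at most $1$. If $C$ is large, then by \eqref{eq:small} all its large elements lie in $\mc O_f(\pi,\omega)$.
\end{proof}

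\begin{proof}[Proof of Corollary \ref{cor}]
After a shift, the set in (a) contains two of the six sets $\mc O_f(\pi,\omega)$ with $k=3$ and is disjoint from the other four. Each of the six has logarithmic density $1/6$.

For (b), take $\log f(n)=\sum_{p\mid n}2^p$, which does not have finite concentration. If $P^+(a)<P^+(b)$ then $f(a)<f(b)$. The numbers $P^+(n+j)$ are distinct unless one of them is at most $k$, and this happens on a set of density zero. Now apply Theorem \ref{thm:equi}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{DKD} J.-M. De Koninck and N. Doyon, On the distance between smooth numbers, \emph{Integers} 11 (2011), 647--669.
\bibitem{Ell} P.D.T.A. Elliott, \emph{Probabilistic Number Theory I}, Springer, 1979.
\bibitem{Erd} P. Erd\H os, On the distribution function of additive functions, \emph{Ann. of Math.} 47 (1946), 1--20.
\bibitem{EP} P. Erd\H os and C. Pomerance, On the largest prime factors of $n$ and $n+1$, \emph{Aequationes Math.} 17 (1978), 311--321.
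\bibitem{GTlin} B. Green and T. Tao, Linear equations in primes, \emph{Ann. of Math.} 171 (2010), 1753--1850.
\bibitem{GTnil} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012), 465--540.
\bibitem{GTmob} B. Green and T. Tao, The M\"obius function is strongly orthogonal to nilsequences, \emph{Ann. of Math.} 175 (2012), 541--566.
\bibitem{GTZ4} B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers $U^4$-norm, \emph{Glasg. Math. J.} 53 (2011), 1--50.
\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers $U^{s+1}[N]$-norm, \emph{Ann. of Math.} 176 (2012), 1231--1372.
\bibitem{KM} O. Klurman and A.P. Mangerel, Monotone chains of Fourier coefficients of Hecke cusp forms, arXiv:2009.03225.
\bibitem{Man} A.P. Mangerel, On S\'ark\"ozy's local extrema conjectures, arXiv:2610.08424.
\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l{} and T. Tao, Fourier uniformity of bounded multiplicative functions in short intervals on average, \emph{Invent. Math.} 220 (2020), 1--58.
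\bibitem{MRTTZ} K. Matom\"aki, M. Radziwi\l\l, T. Tao, J. Ter\"av\"ainen and T. Ziegler, Higher uniformity of bounded multiplicative functions in short intervals on average, \emph{Ann. of Math.} 197 (2023), 739--857.
\bibitem{McN} R. McNamara, A counterexample to Hildebrand's conjecture on stable sets, arXiv:2312.08544.
\bibitem{Dick} OpenAI, The joint Dickman law for consecutive integers, preprint, 24 September 2026, github.com/openai/math.
\bibitem{QRH} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane $\mathrm{Re}\,s>7/8$, preprint, 30 September 2026, github.com/openai/math.
\bibitem{Pil} C. Pilatte, Improved bounds for the Fourier uniformity conjecture, arXiv:2604.26564.
\bibitem{Ruz} I.Z. Ruzsa, On the concentration of additive functions, \emph{Acta Math. Acad. Sci. Hungar.} 36 (1980), 215--232.
\bibitem{Sar} A. S\'ark\"ozy, Unsolved problems in number theory, \emph{Period. Math. Hungar.} 42 (2001), 17--35.
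\bibitem{Tao1} T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, \emph{Forum Math. Pi} 4 (2016), e8.
\bibitem{Tao2} T. Tao, Equivalence of the logarithmically averaged Chowla and Sarnak conjectures, in \emph{Number Theory: Diophantine Problems, Uniform Distribution and Applications}, Springer, 2017, 391--421.
\bibitem{TTodd} T. Tao and J. Ter\"av\"ainen, Odd order cases of the logarithmically averaged Chowla conjecture, \emph{J. Th\'eor. Nombres Bordeaux} 30 (2018), 997--1015.
\bibitem{TTval} T. Tao and J. Ter\"av\"ainen, Value patterns of multiplicative functions and related sequences, \emph{Forum Math. Sigma} 7 (2019), e33.
\bibitem{TZ} T. Tao and T. Ziegler, Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors, \emph{Discrete Anal.} (2016), no.~13.
\bibitem{Ter} J. Ter\"av\"ainen, On binary correlations of multiplicative functions, \emph{Forum Math. Sigma} 6 (2018), e10.
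\bibitem{Wal} M.N. Walsh, Stability under scaling in the local phases of multiplicative functions, arXiv:2310.07873.
\bibitem{Yang} Z. Yang, Note on the largest prime factors of consecutive integers II, arXiv:2611.25495.
\end{thebibliography}
\end{document}
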